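\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title[Mixing the Ising gauge theory up to its critical point]{Mixing the Ising gauge theory up to its critical point by eroding currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\fff{{\mathcal F}}
\def\bbb{{\mathcal B}}
\def\uuu{{\mathcal U}}
\def\ppp{{\mathcal P}}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{abstract}
We show that the Glauber dynamics of the three-dimensional $\Z_2$ lattice gauge theory slows down exactly at the deconfinement point. On a torus of side $L$, it satisfies a uniform logarithmic Sobolev inequality and mixes in time $O(\log L)$ throughout the confined phase, whereas it needs a time at least $e^{cL}$ throughout the deconfined phase. Rapid mixing was previously known at small coupling. The main step is strong spatial mixing for the dual loop $O(1)$ model with arbitrary boundary sources. It is proved by means of a walk which erodes the Ising coupling constants, adapted from the process by which Lupu, Sabot and Tarr\`es invert the coupling of the free field with a loop-soup. The results hold for the dual of the Ising model in every dimension $d\ge3$.
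\end{abstract}
\maketitle

\section{Introduction}

The $\Z_2$ lattice gauge theory, or Ising gauge theory, was introduced by Wegner \cite{Weg} as a spin system with a phase transition but no local order parameter. In dimension three it is dual to the Ising model, and its ``confined'' phase corresponds to the ordered phase of the latter. It also describes the flux loops of the three-dimensional toric code at positive temperature. A basic question is whether its Glauber dynamics is fast in the whole confined phase.

For the Ising model above the critical temperature, the analogous statement is due to Martinelli and Olivieri \cite{MO}, who used monotonicity to deduce it from weak spatial mixing. The four-spin interaction of the gauge theory is not monotone. The general theory \cite{SZ,MO,Ces} then asks for \textit{strong} spatial mixing: influences have to decay also along the boundary of a box, whatever the boundary condition. Weak mixing implies strong mixing in dimension two \cite{MOS}, but not in dimension three, where a boundary layer can have a phase transition of its own.

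Stahl, Placke, Khemani and Li \cite{SPKL} proved that the dynamics of the three-dimensional theory is slow at large coupling. Malacan \cite{Mal} proved, for the whole family of Wegner's models, slow mixing at large coupling and logarithmic mixing at couplings small enough for Dobrushin's condition. On the static side, weak mixing is known up to the critical point. It was obtained by Duminil-Copin, Goswami and Raoufi \cite{DGR} for the supercritical FK-Ising model, and by Hansen and Klausen \cite{HK} for the loop $O(1)$ model, which is the law of the flux loops. Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} proved local uniqueness for supercritical double currents, uniformly in the boundary sources. To our knowledge, neither strong mixing nor rapid mixing of the gauge theory was known in the whole confined phase.

Our tool comes from another subject. In \cite{LST}, following \cite{ST}, Lupu, Sabot and Tarr\`es recover a loop-soup from a Gaussian free field by running a self-interacting walk. That walk consumes Poisson stacks on the edges, and what it leaves behind is again an Ising system, with lowered coupling constants. The ratios of Ising correlations which drive it become connectivity conditions once an FK configuration is added to the state. Here we use such a walk to carry a perturbation of the boundary condition into the bulk, where FK connectivity absorbs it.

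\medskip

We now define the model. Let $d\ge3$, $L\ge4$ and $\T_L=(\Z/L\Z)^d$. Sets of vertices, of edges and of plaquettes (unit squares) are seen as vectors over $\Z/2\Z$. Thus $+$ is the symmetric difference, $\partial$ is the boundary operator modulo $2$, and a single cell is identified with the corresponding singleton. For $\beta\in(0,\infty)$, let $\mu=\mu_{L,\beta}$ be the probability measure on sets $s$ of plaquettes of $\T_L$ given by
\begin{equation}\label{mu}
\mu(s)\propto\vartheta^{|\partial s|},\qquad\vartheta=\tanh\beta.
\end{equation}
In the \textit{Glauber dynamics}, the state of each plaquette is resampled at rate $1$ from its conditional law given all the others. We denote by $\mathbf P_t$ the semigroup, and by $t_{\rm mix}$ the first time at which $\max_s\|\mathbf P_t(s,\cdot)-\mu\|_{\rm TV}\le1/4$.

For $d=3$, plaquettes correspond to edges of the dual torus. Set $\tau_e=-1$ if the plaquette crossed by the dual edge $e$ is in $s$, and $\tau_e=+1$ otherwise. Then \eqref{mu} becomes the \textit{Ising gauge theory}
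$$
\mu(\tau)\propto\exp\Big(K\sum_{\text{dual plaquettes }P}\ \prod_{e\in P}\tau_e\Big),\qquad e^{-2K}=\tanh\beta,
$$
and the dynamics is its usual single-edge heat-bath dynamics. Let $\beta_c$ be the critical point of the Ising model on $\Z^d$, and $e^{-2K_c}=\tanh\beta_c$. The confined phase $K<K_c$ is the range $\beta>\beta_c$. For $d\ge4$, \eqref{mu} is Wegner's model with spins on the $(d-2)$-cells.

Our main result, Theorem \ref{ThmDyn}, states that $t_{\rm mix}=O(\log L)$ for every $K<K_c$, and that $t_{\rm mix}$ is at least exponential in $L$ for every $K>K_c$. The first assertion is the substantial one, and it rests on the strong mixing estimate of Theorem \ref{ThmSSM}. We do not treat $K=K_c$.

\medskip

Section \ref{SecFK} contains the background on the Ising model. We introduce partition functions with sources in Section \ref{SecZ}, relate them to the FK model in Section \ref{SecCoupling}, and quote three known theorems in Section \ref{SecKnown}. In Section \ref{SecBulk} we deduce an estimate for sources far from the boundary.

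Section \ref{SecResults} presents the eroding walk and the statements of our results. Theorem \ref{ThmSSM} is proved in Section \ref{SecProofSSM}. Theorem \ref{ThmDyn} is proved in Section \ref{SecProofDyn}, first for boxes and then for the torus.

Throughout, $c$ and $C$ are positive constants which depend only on $d$ and $\beta$ and may change from line to line. Distances and diameters refer to the sup norm. We write $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\bd\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. A set of vertices is identified with the graph it induces.

\section{Ising correlations and the FK representation}\label{SecFK}

\subsection{Partition functions with sources}\label{SecZ}
Let $G=(V,E)$ be a finite graph with couplings $J\in[0,\infty)^E$. For a set of \textit{sources} $A\subset V$, put $\sigma_A=\prod_{x\in A}\sigma_x$ and
$$
Z_J(A)=2^{-|V|}\sum_{\sigma\in\{\pm1\}^V}\sigma_A\,e^{\sum_eJ_e\sigma_{\partial e}}
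=\sum_{\substack{\eta\subset E\\ \partial\eta=A}}\ \prod_{e\in\eta}\sinh J_e\prod_{e\notin\eta}\cosh J_e .
$$
This is also the total weight of the random currents with sources $A$. We write $Z_G$ when all the couplings equal $\beta$. As $Z_J$ is a Fourier transform on $\{\pm1\}^V$,
\begin{equation}\label{conv}
Z_{J+J'}(A)=\sum_{S\subset V}Z_J(S)\,Z_{J'}(A+S).
\end{equation}
In particular, if $J'$ is obtained from $J$ by lowering $J_e$ by an amount $\kappa\in[0,J_e]$, then
\begin{equation}\label{erode}
Z_J(A)=\cosh\kappa\ Z_{J'}(A)+\sinh\kappa\ Z_{J'}(A+\partial e).
\end{equation}
The bijection $\eta\mapsto\eta+e$ shows that, if $J_e>0$,
\begin{equation}\label{toggle}
\tanh J_e\ Z_J(A)\le Z_J(A+\partial e)=\frac{\partial}{\partial J_e}Z_J(A)\le\coth J_e\ Z_J(A).
\end{equation}
Hence $Z_J(A)>0$ implies $Z_J(A+u+v)>0$ whenever $u$ and $v$ are joined by a path of edges with positive couplings.

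\subsection{The coupling with FK-Ising and its inverse}\label{SecCoupling}
The \textit{loop $O(1)$ model} on $G$ with sources $A$ is the law on $\{\eta\subset E\,\vert\,\partial\eta=A\}$ proportional to $\vartheta^{|\eta|}$. The free \textit{FK-Ising model} is the law $\phi_G$ on sets $\omega\subset E$ proportional to $(e^{2\beta}-1)^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ is the number of clusters. The wired measure on $\Lambda_n$ is denoted $\phi^1_{\Lambda_n}$. We use freely the FKG inequality, the domain Markov property and the comparison between boundary conditions \cite{Gri}. Let $\fff_A$ be the increasing event that every cluster contains an even number of points of $A$. For the following, see \cite{GJ,LW,ADTW}.

\begin{theorem}[\textbf{Loop $O(1)$ and FK-Ising}]\label{ThmCoupling}
We have $Z_G(A)=Z_G(\emptyset)\phi_G(\fff_A)$. Assume this is positive. Sample $\omega$ according to $\phi_G(\cdot\,\vert\,\fff_A)$, and then $\eta$ uniformly among the subsets of $\omega$ with $\partial\eta=A$. Then $\eta$ follows the loop $O(1)$ model with sources $A$.
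\end{theorem}

Indeed, give the weight $\vartheta^{|\omega|}(1-\vartheta)^{|E\setminus\omega|}$ to each pair $\eta\subset\omega$ with $\partial\eta=A$. The sum over $\omega$ is $\vartheta^{|\eta|}$. For fixed $\omega$, there are $2^{|\omega|-|V|+k(\omega)}$ choices of $\eta$ if $\omega\in\fff_A$ and none otherwise, and $2\vartheta/(1-\vartheta)=e^{2\beta}-1$.

\subsection{The FK-Ising model away from criticality}\label{SecKnown}
We rely on three known results. The first is due to Bodineau \cite{Bod}; see also \cite{Sev}.

\begin{theorem}[\textbf{Slab percolation}]\label{ThmSlab}
Let $\beta>\beta_c$. There are $h\ge1$ and $\alpha>0$ such that, for all $n\ge h$ and all vertices $x,y$ of $S_n=[-h,h]^{d-2}\times[-n,n]^2$, we have $\phi_{S_n}(x\leftrightarrow y)\ge\alpha$.
\end{theorem}

The second is \cite[Corollary 1.4]{DGR}, applied to the events that the edges of $\Lambda_{2n+1}$ which are not in $\Lambda_{2n}$ are all open, or all closed.

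\begin{theorem}[\textbf{Weak mixing}]\label{ThmWeak}
Let $\beta>\beta_c$. For every event $H$ depending on the edges of $\Lambda_n$, we have $|\phi^1_{\Lambda_{2n}}(H)-\phi_{\Lambda_{2n}}(H)|\le Ce^{-cn}$.
\end{theorem}

The third goes back to \cite{ABF}. In this form it is contained in \cite[Theorem 1.2]{DRT}.

\begin{theorem}[\textbf{Sharpness}]\label{ThmSharp}
Let $\beta<\beta_c$. Then $\phi^1_{\Lambda_n}(0\leftrightarrow\bd\Lambda_n)\le Ce^{-cn}$.
\end{theorem}

\subsection{Sources far from the boundary}\label{SecBulk}
In this subsection $\beta>\beta_c$. The next two lemmas are close to the unique crossing and weak mixing estimates of \cite{HK}. We prove the versions that we need. The first proof is the classical slab-by-slab argument, as in \cite{Pis}.

\begin{lemma}\label{LemUnique}
Let $r\ge1$ and let $\uuu$ be the event that at most one cluster in $\Lambda_{5r}$ has diameter at least $r$. For every non-empty increasing event $H$,
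$$\phi_{\Lambda_{5r}}(\uuu\,\vert\,H)\ge1-Ce^{-cr}.$$
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $\psi=\phi_{\Lambda_{5r}}(\cdot\,\vert\,H)$. Call \textit{layer} in direction $i$ a set $T=\{z\in\Lambda_{5r}\,\vert\,a\le z_i\le a+2h\}$ with $[a,a+2h]\subset[-5r,5r]$. Two points of $T$ which differ in one coordinate lie in a copy of $S_{5r}$ contained in $T$. By Theorem \ref{ThmSlab} and FKG, $\phi_T(x\leftrightarrow y)\ge\alpha^d$ for all $x,y\in T$. Under $\psi$, given the edges not in $T$, the configuration in $T$ follows an FK measure with some boundary condition, conditioned on an increasing event. It therefore dominates $\phi_T$, and
\begin{equation}\label{layer}
\psi(x\leftrightarrow y\text{ in }T\,\vert\,\text{edges not in }T)\ge\alpha^d,\qquad x,y\in T.
\end{equation}

Fix a direction $i$, an interval $[a,a+r]\subset[-5r,5r]$ and two points $x,y$ with $x_i=y_i=a$. Let $a_j=a+j(2h+1)$. For $j\ge1$ with $a_j\le a+r$, consider the open edges in $\{a\le z_i\le a_j\}$ which do not lie in the hyperplane $\{z_i=a_j\}$. Let $D_j$ be the event that these edges connect both $x$ and $y$ to that hyperplane, but not to each other. Then $D_{j+1}\subset D_j$, and $D_j$ does not depend on the layer starting at $a_j$. We apply \eqref{layer} in that layer to two points reached from $x$ and from $y$, and get $\psi(D_{j+1})\le(1-\alpha^d)\psi(D_j)$. By a union bound, with probability at least $1-Ce^{-cr}$, no two distinct clusters have projections on a coordinate axis which share an interval of length $r$.

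Next apply \eqref{layer} to two opposite corners in each of $cr$ disjoint layers. With probability at least $1-Ce^{-cr}$, for $i=1$ and for $i=2$ some cluster crosses $\Lambda_{5r}$ in all directions other than $i$. When all these events occur, the two clusters coincide, since both cross in direction $3$. This cluster crosses in every direction, so it coincides with any cluster of diameter at least $r$.
\end{proof}

\begin{lemma}\label{LemBulk}
For each $r\ge1$ there are positive functions $F_r$ and $G_r$ such that, for all $B\subset\bd\Lambda_{5r}$ and $X\subset\Lambda_r$ with $|X|\le2$ and $|B|+|X|$ even,
$$
1-Ce^{-cr}\le\frac{Z_{\Lambda_{5r}}(B+X)}{F_r(B)\,G_r(X)}\le1 .
$$
\end{lemma}

\begin{proof}
Write $\phi=\phi_{\Lambda_{5r}}$. Let $O_B$ be the event that every cluster disjoint from $\Lambda_{4r}$ contains an even number of points of $B$. Let $I_X$ be the event that every cluster contained in $\Lambda_{2r-1}$ contains an even number of points of $X$. Both are increasing, and
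$$
O_B\cap I_X\cap\uuu\subset\fff_{B+X}\subset O_B\cap I_X .
$$
For the first inclusion, note that on $O_B\cap I_X$ every cluster of diameter less than $r$ contains an even number of points of $B+X$. On $\uuu$ at most one cluster remains, and $|B+X|$ is even. By Lemma \ref{LemUnique} with $H=O_B\cap I_X$, the ratio $\phi(\fff_{B+X})/\phi(O_B\cap I_X)$ lies in $[1-Ce^{-cr},1]$.

The event $O_B$ does not depend on the edges of $\Lambda_{4r}$, and $I_X$ depends only on those of $\Lambda_{2r}$. So $\phi(I_X\vert O_B)$ lies between $\phi_{\Lambda_{4r}}(I_X)$ and $G_r(X):=\phi^1_{\Lambda_{4r}}(I_X)$, which differ by at most $Ce^{-cr}$ by Theorem \ref{ThmWeak}. Moreover $I_X$ occurs if the points of $X$ are all connected to $\bd\Lambda_{4r}$, so that $G_r(X)\ge c$ by FKG and $\beta>\beta_c$. We conclude by Theorem \ref{ThmCoupling}, with $F_r(B)=Z_{\Lambda_{5r}}(\emptyset)\phi(O_B)$.
\end{proof}

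\section{The eroding walk and the mixing theorems}\label{SecResults}

\subsection{Description of the walk}\label{SecWalk}
Fix a finite graph with a distinguished edge $e_*$, whose coupling will always be $\beta$. When $Z_J(A)>0$, set
$$
g_J(A)=\frac{Z_J(A+\partial e_*)}{Z_J(A)} .
$$
By \eqref{toggle}, $g_J(A)\in[\vartheta,1/\vartheta]$. A \textit{state} is a quadruple $(J,A,u,v)$, where $u$ and $v$ are vertices, such that $Z_J(A)>0$ and $Z_J(A+u+v)>0$. We call $u$ and $v$ the \textit{walkers}. The \textit{discrepancy} of the state is
$$
D=g_J(A)-g_J(A+u+v).
$$
It vanishes if $u=v$.

Let $e=\{u,u'\}\ne e_*$ and $0<\kappa\le J_e$. A \textit{step} of the walker $u$ along $e$ with erosion $\kappa$ consists of the following:
\begin{itemize}
\item lower $J_e$ by $\kappa$, and call $J'$ the new couplings;
\item sample independent Bernoulli variables $\xi$ and $\xi'$ with parameters $p(A)$ and $p(A+u+v)$, where $p(S)=\sinh\kappa\,Z_{J'}(S+\partial e)/Z_J(S)$;
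\item replace $A$ by $A+\xi\,\partial e$;
\item move the walker to $u'$ if $\xi\ne\xi'$, and leave it at $u$ otherwise.
\end{itemize}
Steps of $v$ are defined in the same way.

\begin{proposition}\label{PropMart}
The outcome of a step is a.s.\ a state, and its expected discrepancy is $D$. Hence $D$ is a martingale along any adaptively chosen sequence of steps.
\end{proposition}

\begin{proof}
By the last rule, the two source sets after the step are $A+\xi\,\partial e$ and $A+u+v+\xi'\partial e$. By \eqref{erode}, $1-p(S)=\cosh\kappa\,Z_{J'}(S)/Z_J(S)$. So both new source sets have a.s.\ positive $Z_{J'}$. Dividing \eqref{erode} for the sources $S+\partial e_*$ by $Z_J(S)$ gives
$$
g_J(S)=(1-p(S))\,g_{J'}(S)+p(S)\,g_{J'}(S+\partial e).
$$
Here a term of probability zero is absent, by \eqref{toggle} for the edge $e_*$. It remains to subtract the identities for $S=A$ and $S=A+u+v$.
\end{proof}

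\begin{remark}
A random current can be seen as a family of Poisson stacks on the intervals $[0,J_e]$, conditioned on its sources. Then $\xi$ and $\xi'$ are the parities of the numbers of points uncovered when a length $\kappa$ is removed from the stacks of two independent currents. So this is a two-current version of the process of \cite{LST}, in which we choose the edge to erode. The feature of \cite{LST} that matters here is that a walker can travel while lowering the couplings by an arbitrarily small amount.

With $\kappa=J_e$ the walk deletes the edges that it examines. It is then an exploration in the spirit of the backbone of \cite{Aiz}, and of the disagreement paths used in \cite{vdB,CZ}, where monomers or an external field stop the path. We have no such killing.
\end{remark}

\subsection{Strong spatial mixing}
A \textit{block} is a product graph $M=I_1\times\dots\times I_d$ in which each \textit{side} $I_j$ is a path or a cycle. The length of a side is its number of edges. A block is a \textit{box} if all its sides are paths. We denote by $\bd M$ the set of vertices having a coordinate which is an end of a path.

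\begin{theorem}[\textbf{Strong spatial mixing}]\label{ThmSSM}
Let $d\ge3$ and $\beta>\beta_c$. There are $c,C_0>0$ with the following property. Let $2\le t\le n$ be integers with $t\ge C_0\log n$, and let $M=[0,t]\times I_2\times\dots\times I_d$ be a block whose sides have lengths in $[t,n]$. Then, for all sets of even cardinality $A\subset\bd M$, $X\subset\{x_1=0\}$ and $Y\subset\{x_1=t\}$,
\begin{equation}\label{SSM}
\left|\log\frac{Z_M(A)\,Z_M(A+X+Y)}{Z_M(A+X)\,Z_M(A+Y)}\right|\le e^{-ct}.
\end{equation}
\end{theorem}

The difference with Lemma \ref{LemBulk} is that $X$ and $Y$ both lie on the boundary, and that the boundary between them carries arbitrary sources.

\subsection{The dynamical phase transition}
For a set $Q$ of plaquettes, let $\mu_Q$ be the conditional expectation under $\mu$ given the states of the plaquettes not in $Q$. For $f>0$ put
$$
H_Q(f)=\mu\big[f\log(f/\mu_Qf)\big].
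$$
When $Q$ contains all the plaquettes, this is the entropy $\Ent_\mu(f)$. The Dirichlet form of the dynamics is $\mathcal E(f,f)=\sum_P\mu[(f-\mu_Pf)^2]$, where $P$ runs over single plaquettes.

\begin{theorem}[\textbf{Sharp dynamical transition}]\label{ThmDyn}
Let $d\ge3$.

i) If $\beta>\beta_c$, that is $K<K_c$, then for all $L$ and all $f>0$,
\begin{equation}\label{AT}
\Ent_\mu(f)\le C\sum_PH_P(f).
\end{equation}
Consequently $\Ent_\mu(f^2)\le C\mathcal E(f,f)$, and
\begin{equation}\label{TV}
\max_s\|\mathbf P_t(s,\cdot)-\mu\|_{\rm TV}\le CL^{d/2}e^{-ct},\qquad t_{\rm mix}\le C\log L .
\end{equation}

ii) If $\beta<\beta_c$, that is $K>K_c$, then $t_{\rm mix}\ge e^{cL}$ for all large $L$.
\end{theorem}

The proof also gives i) for the dynamics on the plaquettes of a cube with any frozen boundary condition; see Proposition \ref{PropBox}.

\begin{corollary}
If $\beta>\beta_c$, the Glauber dynamics on $\Z^d$ has a unique invariant measure $\mu_\infty$, and $\|\mathbf P_tf-\mu_\infty(f)\|_\infty\le C_fe^{-ct}$ for every local function $f$.
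\end{corollary}

\begin{proof}
Run the dynamics on $\Z^d$ and on a torus of side $L=\lceil at\rceil$, with the same initial condition and the same updates within distance $L/3$ of the origin. They give the same value to $f$ at time $t$, unless a chain of successive updates of neighboring plaquettes travels from distance $L/4$ to the support of $f$. For a large constant $a$, a union bound shows that this has probability at most $C_fe^{-t}$. By \eqref{TV}, $\sup\mathbf P_tf-\inf\mathbf P_tf\le C_fe^{-ct}$. An invariant measure exists by compactness, and its value on $f$ lies between these two numbers.
\end{proof}

\section{Proof of Theorem \ref{ThmSSM}}\label{SecProofSSM}

Let us outline the argument. We take $e_*$ in the face $\{x_1=t\}$ and bound the discrepancy created by two walkers on the opposite face. In step 1 we run the walkers until they meet or reach the intact part of $M$. In step 2 they try to run a fixed distance $w$ into the bulk with very little erosion. This succeeds with a small probability, which does not depend on $t$, and a failure still leaves only two walkers. In step 3 we show by Lemma \ref{LemBulk} that a success contracts the discrepancy. In step 4 we solve the resulting recursion.

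Fix an edge $e_*$ of the face $\{x_1=t\}$. For $0\le k\le t$, say that a state $(J,A,u,v)$ on $M$ has \textit{depth} $k$ if
\begin{itemize}
\item $J\le\beta$, and $J_e=\beta$ for every edge with both ends in $\{x_1\ge k\}$;
\item $A\subset\{x_1\le k\}\cup\bd M$, and $u,v\in\{x_1\le k\}$.
\end{itemize}
Let $\delta_k$ be the supremum of $|D|$ over the states of depth $k$. Then $\delta_k\le1/\vartheta$.

Let $w\ge100$ be an integer such that $\kappa:=e^{-w}\le\beta/4$. It will be chosen in step 4, depending only on $d$ and $\beta$. Let $\ell=\lfloor t/4\rfloor$. The constant $C_0$ is chosen last, so we may assume $\ell>w$. In steps 1 to 3 we fix $k\le t-2\ell$ and start from a state of depth $k$.

\medskip

\noindent{\bf Step 1:}
Suppose that $u\ne v$ and that one walker, say $u$, lies in $\{x_1<k\}$. The vertex $u$ belongs to one of the sets $A$ and $A+u+v$, both of which have positive $Z_J$. So some edge $e$ at $u$ has $J_e>0$. Make a step along $e$ with erosion $J_e$. The new state still has depth $k$, and one more coupling vanishes. After a bounded number of such steps, either $u=v$ or both walkers lie on $\{x_1=k\}$.

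By Proposition \ref{PropMart}, in order to bound $\delta_k$ it is thus enough to consider states of depth $k$ with $u_1=v_1=k$.

\medskip

\noindent{\bf Step 2:}
For $w\le r\le\ell$, call a vertex $a$ \textit{$r$-interior} if $a_1=k+r$ and $a$ is at distance at least $r$ from $\bd M$. To a vertex $x$ with $x_1=k$ we associate an $r$-interior vertex $x^{(r)}$ as follows. Its first coordinate is $k+r$. For $j\ge2$, its $j$-th coordinate is $x_j$ if $I_j$ is a cycle, and is the point of $[r,n_j-r]$ closest to $x_j$ if $I_j=[0,n_j]$. Then $x^{(w)}$ is at distance $w$ from $x$, and $x^{(r+1)}$ is at distance $1$ from $x^{(r)}$.

Choose shortest lattice paths from $u$ to $u^{(w)}$ and from $v$ to $v^{(w)}$. Each has at most $dw$ edges, all in $\{k\le x_1\le k+w\}$. Make steps with erosion $\kappa$, first of $u$ along its path and then of $v$ along its path, for as long as $(\xi,\xi')=(0,1)$. This outcome advances the walker and leaves $A$ unchanged. At the first other outcome we stop and declare a \textit{failure}. The state then has depth $k+w+1$. If there is no failure we declare a \textit{success}.

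Each edge is used at most twice, so the couplings along the paths stay at least $\beta/2$. By \eqref{toggle}, at each step the odds $p(S)/(1-p(S))$ lie between $\tanh\kappa\,\tanh(\beta/2)$ and $\tanh\kappa\,\coth(\beta/2)$. Hence the probability of success is at least some $q_0=q_0(d,\beta,w)>0$.

\medskip

\noindent{\bf Step 3:}
Let $(J,A,u^{(w)},v^{(w)})$ be the state after a success. We still have $A\subset\{x_1\le k\}\cup\bd M$. On the edges of $\{x_1\ge k\}$ the couplings are positive, they differ from $\beta$ only in $\{x_1\le k+w\}$, and they satisfy
\begin{equation}\label{little}
\sum_{e\subset\{x_1\ge k\}}(\beta-J_e)\le2dwe^{-w}.
\end{equation}
In particular $Z_J(A+a+b)>0$ for all $a,b\in\{x_1\ge k\}$.

\begin{lemma}\label{LemMove}
There are $c_1,C_1>0$, depending on $d$ and $\beta$ but not on $w$, such that the following holds. Let $w\le r\le\ell$, let $a$ be $r$-interior, let $a'$ be at distance $1$ from $a$, and let $b$ satisfy $k\le b_1\le k+r+1$. Then
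$$
|g_J(A+a+b)-g_J(A+a'+b)|\le C_1e^{-c_1r}\,\delta_{k+2r}.
$$
\end{lemma}

\begin{proof}
Let $m=\lfloor r/100\rfloor\ge1$, and define
$$
(\rho,A',X,X')=
\begin{cases}
(m,\ A+b,\ a,\ a')&\text{if }\operatorname{dist}(a,b)>5m,\\
(5m,\ A,\ a+b,\ a'+b)&\text{otherwise.}
\end{cases}
$$
We have to compare $g_J(A'+X)$ and $g_J(A'+X')$. Let $\Lambda$ be the cube of radius $5\rho\le r/4$ centered at $a$. It is disjoint from $A'$ and from $\partial e_*$, and $X,X'$ lie within distance $\rho$ of its center.

Write $J=J^{\rm in}+J^{\rm out}$, where $J^{\rm in}$ is the restriction of $J$ to the edges of $\Lambda$. The vertices of $\Lambda\setminus\bd\Lambda$ are isolated for $J^{\rm out}$. So \eqref{conv} gives
$$
Z_J(A'+X)=\sum_BZ_{J^{\rm in}}(B+X)\,Z_{J^{\rm out}}(A'+B),
$$
where $B$ runs over the subsets of $\bd\Lambda$ with $|B|+|X|$ even. The vertices of $\bd\Lambda$ are joined to each other by edges with $J^{\rm out}>0$, in the cube of radius $5\rho+1$. Since the sum is positive, all the numbers $Z_{J^{\rm out}}(A'+B)$ are therefore positive. The same expansion holds with $A'+\partial e_*$ in place of $A'$, and with $X'$ in place of $X$. Thus
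\begin{equation}\label{average}
g_J(A'+X)-g_J(A'+X')=\sum_B\big(\pi_X(B)-\pi_{X'}(B)\big)\,g_{J^{\rm out}}(A'+B),
\end{equation}
where $\pi_X$ is the probability measure proportional to $Z_{J^{\rm in}}(B+X)Z_{J^{\rm out}}(A'+B)$, and similarly for $\pi_{X'}$.

For $y,z\in\bd\Lambda$, the quadruple $(J^{\rm out},A'+B,y,z)$ is a state of depth $k+2r$. One can pass from any $B$ to any other by changing two points at a time. Hence the oscillation of $B\mapsto g_{J^{\rm out}}(A'+B)$ is at most $|\bd\Lambda|\,\delta_{k+2r}\le Cr^{d-1}\delta_{k+2r}$.

It remains to compare $\pi_X$ and $\pi_{X'}$. If $r\ge2w$, then $\Lambda\subset\{x_1>k+w\}$ and $Z_{J^{\rm in}}=Z_\Lambda$. If $r<2w$, we integrate the bound on the derivative in \eqref{toggle} and use \eqref{little}. For every $S\subset\Lambda$ of even cardinality this gives
$$
0\le\log\frac{Z_\Lambda(S)}{Z_{J^{\rm in}}(S)}\le2dwe^{-w}\coth(\beta/2)\le Ce^{-r/4}.
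$$
Now apply Lemma \ref{LemBulk} at scale $\rho\ge r/200$. In both cases, $\pi_X$ and $\pi_{X'}$ are within total variation distance $Ce^{-cr}$ of the probability measure proportional to $F_\rho(B)Z_{J^{\rm out}}(A'+B)$. The lemma follows from \eqref{average}.
\end{proof}

For $r=w,\dots,\ell-1$, move the two sources according to
$$
(u^{(r)},v^{(r)})\longrightarrow(u^{(r+1)},v^{(r)})\longrightarrow(u^{(r+1)},v^{(r+1)}).
$$
Then bring $u^{(\ell)}$ to $v^{(\ell)}$ through $\ell$-interior vertices, in at most $n$ moves of length $1$. At the end the two sources cancel. Lemma \ref{LemMove} applies to every move. So the discrepancy after a success is at most, in absolute value,
$$
\Sigma_k=2C_1\sum_{r=w}^{\ell-1}e^{-c_1r}\delta_{k+2r}+C_1ne^{-c_1\ell}\delta_{k+2\ell}.
$$
Together with steps 1 and 2 and Proposition \ref{PropMart}, this yields
\begin{equation}\label{recursion}
\delta_k\le\max_{q\in[q_0,1]}\big((1-q)\,\delta_{k+w+1}+q\,\Sigma_k\big),\qquad0\le k\le t-2\ell .
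\end{equation}

\medskip

\noindent{\bf Step 4:}
We choose the constants in the following order. First take $w$ such that $2C_1\sum_{r\ge w}e^{-c_1r/2}\le1/4$. This fixes $q_0$. Next take $\lambda\in(0,c_1/4]$ such that
$$
\zeta:=e^{\lambda(w+1)}(1-q_0/2)<1 .
$$
Finally take $C_0$ so large that $t\ge C_0\log n$ implies $\ell>w$ and $C_1ne^{-c_1\ell/2}\le1/4$.

Let $\Delta=\max_{0\le j\le t}e^{-\lambda j}\delta_j$. For $k\le t-2\ell$ we have $\Sigma_k\le\frac12e^{\lambda k}\Delta$, and \eqref{recursion} gives $e^{-\lambda k}\delta_k\le\zeta\Delta$. So either $\Delta=0$, or the maximum is attained at some $j>t-2\ell\ge t/2$. In both cases
$$
\delta_0\le\Delta\le\vartheta^{-1}e^{-\lambda t/2}.
$$

Denote by $\Gamma(A,X,Y)$ the logarithm in \eqref{SSM}. If $|X|=2$ and $Y=\partial e_*$, then, with $J\equiv\beta$,
$$
|\Gamma(A,X,Y)|=|\log g_J(A+X)-\log g_J(A)|\le\delta_0/\vartheta .
$$
In general $\Gamma(A,X+X',Y)=\Gamma(A,X,Y)+\Gamma(A+X,X',Y)$, and likewise in the variable $Y$. An even subset of a face is the boundary of a set of edges in a spanning tree of that face. So it is a sum of at most $(n+1)^{d-1}$ sets $\partial e$. As $e_*$ and $A\subset\bd M$ were arbitrary,
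$$
|\Gamma(A,X,Y)|\le(n+1)^{2d-2}\,\vartheta^{-2}e^{-\lambda t/2}.
$$
This is at most $e^{-\lambda t/4}$ if $C_0$ is large enough, and Theorem \ref{ThmSSM} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{ThmDyn}}\label{SecProofDyn}

In Sections \ref{SecBox} and \ref{SecTorus} we assume $\beta>\beta_c$. The passage from strong mixing to \eqref{AT} follows the recursive scheme of \cite{Ces,DPP}. We give the details because Theorem \ref{ThmSSM} concerns $\partial s$ rather than $s$, and because the torus imposes a topological constraint on $\partial s$.

\subsection{Case of a box}\label{SecBox}
We start with the perturbation argument of Holley and Stroock \cite{HS}. For a positive measure $\pi$ of mass $1$ on a finite product space, define $H^\pi_i$ as $H_Q$ above, with $Q$ the $i$-th coordinate. If $a\le\pi/\pi'\le b$ for some product probability measure $\pi'$, then
\begin{equation}\label{perturb}
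\Ent_\pi(f)\le b\Ent_{\pi'}(f)\le b\sum_iH^{\pi'}_i(f)\le\frac ba\sum_iH^\pi_i(f).
\end{equation}
The middle inequality is the tensorization of entropy. For the other two, note that $H^\pi_i(f)$ is the minimum of $\pi[f\log(f/g)-f+g]$ over the functions $g>0$ which do not depend on the $i$-th coordinate. The entropy is the same minimum over constants, and the integrand is non-negative.

\begin{lemma}\label{LemTwo}
Let $Q=Q_1\cup Q_2$, and let $s^1,s^2$ be the restrictions of $s$ to $Q_1\setminus Q_2$ and $Q_2\setminus Q_1$. Assume that, for every configuration outside $Q$, the conditional law $\pi$ of $(s^1,s^2)$ has all its cross-ratios
$$
\frac{\pi(s^1,s^2)\,\pi(\bar s^1,\bar s^2)}{\pi(s^1,\bar s^2)\,\pi(\bar s^1,s^2)}
$$
in $[e^{-\varepsilon},e^{\varepsilon}]$. Then $H_Q\le e^{2\varepsilon}(H_{Q_1}+H_{Q_2})$.
\end{lemma}

\begin{proof}
Let $\bar f=\mu_{Q_1\cap Q_2}f$. For $Q'\in\{Q,Q_1,Q_2\}$ we have the chain rule $H_{Q'}(f)=H_{Q_1\cap Q_2}(f)+H_{Q'}(\bar f)$. So it is enough to prove the inequality for $\bar f$. Given the configuration outside $Q$, this is a function of $(s^1,s^2)$. Fix $(\bar s^1,\bar s^2)$ and apply \eqref{perturb} with $\pi'(s^1,s^2)\propto\pi(s^1,\bar s^2)\pi(\bar s^1,s^2)$.
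\end{proof}

We consider blocks $R\subset\T_L$ whose sides are arcs of length at most $L-2$ or the whole cycle. Let $E(R)$ and $\ppp(R)$ be the sets of edges and of plaquettes with all their vertices in $R$. Write $H_R=H_{\ppp(R)}$, and let $\bbb(R)$ be the space spanned by the boundaries of the plaquettes of $R$. Recall that the quotient of $\{\eta\subset E(R)\,\vert\,\partial\eta=\emptyset\}$ by $\bbb(R)$ has a basis made of one straight cycle for each side of $R$ which is a cycle. For a box this quotient is trivial.

Cut a block $R$, say in the first direction, into two overlapping blocks $R_1$ and $R_2$. Their intersection is one block $M$ if the first side of $R$ is an arc, and consists of two non-adjacent blocks if it is a cycle. Take $Q_i=\ppp(R_i)$. An edge which belongs to a plaquette of $Q_1$ and to one of $Q_2$ lies in $R_1\cap R_2$. Summing \eqref{mu} over the states of the plaquettes of $Q_1\cap Q_2$, we therefore get
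\begin{equation}\label{split}
\pi(s^1,s^2)=f_1(s^1)f_2(s^2)\prod_MW_M(s),\qquad
W_M(s)=\sum_{\eta\in(\partial s\cap E(M))+\bbb(M)}\vartheta^{|\eta|},
\end{equation}
for some positive functions $f_1,f_2$, where $M$ runs over the components of $R_1\cap R_2$.

All the sets $\eta$ in this sum have the same sources $A_M(s)=\partial(\partial s\cap E(M))$. This is an even subset of $\bd M$, since $\partial\partial s=\emptyset$. It is linear in $s$ and does not depend on the plaquettes of $M$. A plaquette of $Q_1\setminus Q_2$ can meet $M$ only in one of its two end faces, and a plaquette of $Q_2\setminus Q_1$ only in the opposite one. Hence
\begin{equation}\label{sources}
A_M(s)=A+X(s^1)+Y(s^2),
\end{equation}
where $A\subset\bd M$ is determined by the configuration outside $Q$, and $X(s^1)$, $Y(s^2)$ are even subsets of opposite faces.

\begin{proposition}\label{PropBox}
Call a box \emph{balanced} if its longest side is at most three times as long as its shortest side. For every balanced box $R\subset\T_L$, we have $H_R\le C\sum_{P\in\ppp(R)}H_P$.
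\end{proposition}

\begin{proof}
Let $\gamma(R)$ be the best constant in this inequality. Let $[0,n]$ be a longest side of $R$, say the first, and let $n_0$ be a large constant. If $n\le n_0$, then $\gamma(R)\le C$ by \eqref{perturb} with $\pi'$ uniform.

If $n>n_0$, put $t=\lfloor\sqrt n\rfloor$. There are at least $\sqrt n/4$ disjoint integer intervals $[a,a+t]$ in $[n/3,2n/3]$. For each of them, cut $R$ into the boxes $R_1,R_2$ with first sides $[0,a+t]$ and $[a,n]$. These sides have lengths in $[n/3,2n/3]$, so $R_1$ and $R_2$ are balanced. The overlap $M$ is a box, so $W_M(s)$ is a constant multiple of $Z_M(A_M(s))$. By \eqref{split}, \eqref{sources} and Theorem \ref{ThmSSM}, Lemma \ref{LemTwo} applies with $\varepsilon=e^{-ct}$. It gives
$$
H_R\le e^{2\varepsilon}\max\big(\gamma(R_1),\gamma(R_2)\big)\Big(\sum_{P\in\ppp(R)}H_P+\sum_{P\in\ppp(M)}H_P\Big).
$$
The overlaps are disjoint for different $a$. Averaging over $a$, we get $\gamma(R)\le(1+C/\sqrt n)\max\gamma(R')$, where $R'$ runs over the boxes obtained by cutting. Along any sequence of such cuts, the longest side shrinks by a factor at most $2/3$ every $d$ cuts. So the product of the factors $1+C/\sqrt n$ is bounded.
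\end{proof}

\subsection{Case of the torus}\label{SecTorus}
When $M$ has cyclic sides, $W_M$ counts only one homology class. We compare it with $Z_M$ by sampling $\eta$ from the FK configuration, as is done without sources in \cite{HKK}.

\begin{lemma}\label{LemHom}
Let $L$ be large and let $M\subset\T_L$ be a block with all sides of length at least $L/5$. For every $\eta_0\subset E(M)$, the loop $O(1)$ model on $M$ with sources $\partial\eta_0$ gives probability at least $c$ to $\eta_0+\bbb(M)$.
\end{lemma}

\begin{proof}
Choose a straight cycle in each cyclic direction of $M$. Divide it into at most $20$ segments, each contained in a copy of $S_{\lfloor L/20\rfloor}$ inside $M$. Let $H$ be the increasing event that the two ends of every segment are connected in the corresponding copy. By Theorem \ref{ThmSlab} and FKG, $\phi_M(H\,\vert\,\fff_{\partial\eta_0})\ge\alpha^{20d}$.

Two paths with the same ends in a box contained in $M$ differ by an element of $\bbb(M)$. So on $H$, the sourceless subsets of $\omega$ represent every class modulo $\bbb(M)$. A uniform subset of $\omega$ with sources $\partial\eta_0$ then has a uniformly distributed class, among at most $2^d$. We conclude by Theorem \ref{ThmCoupling}.
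\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDyn} i)]
For bounded $L$, \eqref{AT} follows from \eqref{perturb}. Let $L$ be large and $t=\lfloor L/4\rfloor$. Let $R$ be a block with all sides of length at least $L/2$, one of which is a cycle. Cut that cycle into the arcs $[0,3t]$ and $[2t,L+t]$. They have lengths in $[L/2,L-2]$ and overlap in $[0,t]$ and $[2t,3t]$. By Lemma \ref{LemHom}, for each of the two components $M$ of the overlap,
$$
c\,Z_M(A_M(s))\le(\cosh\beta)^{|E(M)|}\,W_M(s)\le Z_M(A_M(s)).
$$
By \eqref{split}, \eqref{sources} and Theorem \ref{ThmSSM}, Lemma \ref{LemTwo} applies with $\varepsilon=C$, and $H_R\le C(H_{R_1}+H_{R_2})$. Starting from $\T_L$, we do this in each direction in turn. We end with $2^d$ balanced boxes, and Proposition \ref{PropBox} gives \eqref{AT}.

The conditional probability of either state of a plaquette is at least $\vartheta^4/2$. So the logarithmic Sobolev inequality on two points gives $H_P(f^2)\le C\mu[(f-\mu_Pf)^2]$, whence $\Ent_\mu(f^2)\le C\mathcal E(f,f)$. Finally let $f_t$ be the density of $\mathbf P_t(s,\cdot)$ with respect to $\mu$. By Jensen's inequality and \eqref{AT}, for $t>0$,
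$$
\frac{d}{dt}\Ent_\mu(f_t)=-\sum_P\mu\big[f_t(\log f_t-\mu_P\log f_t)\big]\le-\sum_PH_P(f_t)\le-c\Ent_\mu(f_t).
$$
As $\Ent_\mu(f_0)=-\log\mu(s)\le CL^d$, Pinsker's inequality gives \eqref{TV}.
\end{proof}

\subsection{The deconfined phase}
This part uses the topological bottleneck known from \cite{DKLP,SPKL,Mal}. Theorems \ref{ThmCoupling} and \ref{ThmSharp} make it work up to the critical point.

\begin{proof}[Proof of Theorem \ref{ThmDyn} ii)]
Let $\beta<\beta_c$, let $L$ be large and $m=\lfloor L/10\rfloor$. Call $s$ \textit{small} if every connected component of $\partial s$ has diameter at most $m$. Under $\mu$, the set $\partial s$ follows the sourceless loop $O(1)$ model conditioned on $\bbb(\T_L)$. This is a subgroup of index $2^d$, so by Theorem \ref{ThmCoupling} the conditioning has probability at least $2^{-d}$. Since $\eta\subset\omega$ in that coupling, Theorem \ref{ThmSharp} gives
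$$
\mu(s\text{ is not small})\le2^dL^d\,\phi^1_{\Lambda_m}(0\leftrightarrow\bd\Lambda_m)\le Ce^{-cL}.
$$

For a set $z$ of plaquettes, let $\chi(z)$ be the number, modulo $2$, of its plaquettes of the form $[0,1]^2\times\{y\}$ with $y\in(\Z/L\Z)^{d-2}$. It vanishes on the boundary of every unit $3$-cube. So it vanishes on every $z$ contained in a box with $\partial z=\emptyset$. On the other hand, the set $z_0$ of plaquettes of the plane $(\Z/L\Z)^2\times\{0\}$ has $\partial z_0=\emptyset$ and $\chi(z_0)=1$.

For each connected sourceless set of edges $\eta$ of diameter at most $m$, fix a set of plaquettes $s_\eta$ with $\partial s_\eta=\eta$, lying within distance $m$ of some vertex of $\eta$. For small $s$ let
$$
f(s)=(-1)^{\chi(s+\sum_\eta s_\eta)},
$$
where $\eta$ runs over the components of $\partial s$. Let $f(s)=0$ otherwise. The map $s\mapsto s+z_0$ preserves $\mu$ and changes the sign of $f$. So $\Var_\mu(f)\ge1-Ce^{-cL}$.

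Suppose that $s$ and $s+P$ are both small. The components of their boundaries which do not meet $P$ are the same. So the two arguments of $\chi$ differ by a set with empty boundary, contained in a cube of radius $2m+1$, and $f(s)=f(s+P)$. As $\mu(s+P)\le\vartheta^{-4}\mu(s)$ for all $s$, we get $\mathcal E(f,f)\le CL^de^{-cL}$. The spectral gap is thus at most $Ce^{-cL}$, and $t_{\rm mix}$ is at least $\log2$ times its inverse.
\end{proof}

\end{document}
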